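# Heteroclinic loop areas determine a symplectic map near its horseshoe

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fundamental loop of a heteroclinic tangle encloses the action difference of its two fixed points. It is shown here that the other loops of the tangle determine the dynamics itself. Consider two symplectic maps, with any number of degrees of freedom, whose horseshoes have the same symbolic dynamics and are not confined to hypersurfaces of their stable or unstable manifolds. Corresponding small loops have the same areas to all orders if and only if the horseshoes are related by a smooth transformation that is canonical, and conjugates the maps, to infinite order. For analytic maps the transformation is an exact analytic canonical conjugacy on an open neighborhood. No pinching, nonresonance or symmetry is assumed. In particular, action differences determine the stability matrix and normal form of every periodic orbit in the horseshoe.

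## I. Introduction

Semiclassical theories of chaotic systems, such as trace formulae [1] and wave packet propagation [2], are sums over periodic or heteroclinic orbits. Each orbit contributes a phase, set by its classical action, and an amplitude, set by its stability matrix. The two are normally computed separately, and it is natural to ask how independent they are.

Actions are tied to phase space geometry by the principle of MacKay, Meiss and Percival [3]. Using it, Li and Tomsovic [4] showed that the fundamental loop of a heteroclinic tangle encloses the action difference of the two fixed points. They later expressed the actions of periodic orbits and general trajectories through homoclinic orbits and areas, including for several degrees of freedom [5]. In these relations, areas yield actions.

More is known for one degree of freedom. For planar dispersing billiards, the lengths of orbits that linger near a periodic orbit give its Lyapunov exponent [6] and, under symmetry assumptions, its normal form [7]. Osterman [8] removed the symmetry and obtained an analytic conjugacy near a homoclinic orbit. Florio and Leguil [9], building on Refs. [10,11], proved that periods determine a basic set of a three-dimensional contact flow up to smooth conjugacy. In higher dimensions, Hamenstädt [12] and Gogolev and Rodriguez Hertz [13] proved smoothness of conjugacies between contact Anosov flows. Their results require hyperbolicity on the whole phase space, together with differentiable stable and unstable bundles or pinched exponents.

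I know of no comparable result for horseshoes with two or more degrees of freedom. There the invariant bundles are generally only Hölder continuous, the multipliers may be resonant, and Moser's convergent normal form [14] is unavailable. For general hyperbolic maps, even equality of all periodic stability matrices does not force a smooth conjugacy [15].

This paper treats that case. It borrows the use of small quadrilaterals from Refs. [9–13] and of long passages near a fixed point from Refs. [6–8]. The step from regularity along leaves to joint regularity is in the spirit of Refs. [16,17], but is proved directly.

Section II introduces the loops and their relation to actions. Section III states and proves the theorem, first at a fixed point, then on the whole horseshoe, and finally on a neighborhood for analytic maps. Section IV summarizes.

## II. Background

### A. Horseshoes and their loops

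Let $T$ be a $C^\infty$ diffeomorphism preserving a symplectic form $\Omega$ in dimension $2d$. Let $\Lambda$ be a *basic set*, meaning an infinite, compact, locally maximal, transitive hyperbolic set. Assume that it contains fixed points $X_\alpha$ and $X_\beta$, possibly equal, with unstable and stable manifolds $U(\cdot)$ and $S(\cdot)$. Every transverse heteroclinic cycle lies in such a set. Basic sets without fixed points are covered by passing to a power of $T$ and a mixing component.

The following facts are standard [18].

- Each $X\in\Lambda$ has local unstable and stable *leaves* $U_X$ and $S_X$. They are Lagrangian discs that depend continuously on $X$ in the $C^\infty$ topology. Their intersections with $\Lambda$ are called *slices*.
- For nearby $X,Y\in\Lambda$, the point $R(X,Y)=U_X\cap S_Y$ belongs to $\Lambda$ and lies within $O(|X-Y|)$ of both.
- For $\gamma=\alpha,\beta$, the set $\Lambda\cap S(X_\gamma)$ is dense in every unstable slice, and $\Lambda\cap U(X_\gamma)$ is dense in every stable slice.

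Follow the leaves around the loop $X\to R(X,Y)\to Y\to R(Y,X)\to X$, and let
$$A(X,Y)=\oint p\cdot dq$$
be its area in a Darboux chart. Since the leaves are Lagrangian, the paths within them do not matter. The area is unchanged by iteration as long as the loop stays small.

### B. Areas and action differences

Suppose that $T$ is exact, $T^*(p\cdot dq)-p\cdot dq=dF$. An example is a system of $d$ kicked rotors with potential $V$, for which $F=\frac12|q_{n+1}-q_n|^2-V(q_n)$. Write $F_n=F\circ T^n$. Summing the exactness relation over the iterates of a path gives [3]
$$\int_{U[X,Y]}p\cdot dq=\sum_{n<0}[F_n(Y)-F_n(X)],\qquad \int_{S[X,Y]}p\cdot dq=\sum_{n\ge0}[F_n(X)-F_n(Y)].\tag{1}$$
For a heteroclinic point $R_0\in U(X_\alpha)\cap S(X_\beta)$ with image $R_1$, these sums telescope to the relation of Ref. [4],
$$\int_{U[R_0,R_1]+S[R_1,R_0]}p\cdot dq=F(X_\beta)-F(X_\alpha).\tag{2}$$
For the loops above they give
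$$A(X,Y)=\sum_{n\in\mathbb Z}\big[F_n(R(X,Y))+F_n(R(Y,X))-F_n(X)-F_n(Y)\big].\tag{3}$$

### C. Full horseshoes

Areas cannot detect a degree of freedom that the horseshoe never excites. If $T$ is multiplied by a linear saddle, the areas of $\Lambda\times\{0\}$ do not depend on the multiplier of the saddle. Some condition is therefore needed.

Call $\Lambda$ *full* if no nonempty relatively open part of a slice lies in a $C^\infty$ hypersurface of its leaf. This always holds for $d=1$, because slices have no isolated points. Section III C shows that it also holds for products of full sets and, in every dimension, under a generic condition on one fixed point and one homoclinic orbit.

## III. Theory and Derivations

Primes refer to a second system. A *conjugacy* is a homeomorphism $h:\Lambda\to\Lambda'$ with $hT=T'h$. A sequence is *negligible* if it is $O(e^{-Kn})$ for every $K$.

**Theorem.** *Let $h$ be a conjugacy between full basic sets of $C^\infty$ symplectic maps. The following are equivalent.*

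*(a) For all heteroclinic points $\xi\in\Lambda\cap U(X_\alpha)\cap S_{X_\beta}$ and $\eta\in\Lambda\cap S(X_\alpha)\cap U_{X_\beta}$ near $X_\beta$, the sequence $A'(hT^n\xi,h\eta)-A(T^n\xi,\eta)$ is negligible.*

*(b) For every $k$, $A'(hX,hY)-A(X,Y)=O(|X-Y|^k)$ uniformly on $\Lambda$.*

*(c) The map $h$ extends to a $C^\infty$ diffeomorphism $H$ between neighborhoods of $\Lambda$ and $\Lambda'$ such that $H^*\Omega'-\Omega$ and $HT-T'H$ vanish to infinite order on $\Lambda$.*

*If these hold and the maps and forms are real analytic, then $H$ can be chosen analytic, with $H^*\Omega'=\Omega$ and $HT=T'H$ on a neighborhood of $\Lambda$.*

**Corollary.** *Let $h$ be a conjugacy between full basic sets of exact maps. Suppose that it preserves the differences between the actions per iteration of periodic orbits. Then (c) holds. Corresponding periodic orbits therefore have symplectically conjugate stability matrices and the same formal normal forms.*

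For the corollary, note that $F'\circ h-F$ is Hölder continuous and has the same average $c$ on all periodic orbits. By Livšic's theorem [18] it equals $c+\phi\circ T-\phi$ with $\phi$ continuous. Such terms cancel in Eq. (3), so (b) holds.

The implication (b)⇒(a) is immediate. With $m=\lfloor n/2\rfloor$, one has $A(T^n\xi,\eta)=A(T^{n-m}\xi,T^{-m}\eta)$, and the last two points are exponentially close. The rest of this section proves the remaining assertions.

### A. Coordinates near a fixed point

Place $X_\beta$ at the origin. Let $e^{-\chi_1}\ge\dots\ge e^{-\chi_d}$ be the moduli of its contracting multipliers, and let $\chi=\mathrm{diag}(\chi_i)$. Choose coordinates with $\Omega=dx\wedge dy$ in which the linearized map commutes with
$$\delta_t(x,y)=(e^{-t\chi}x,\,e^{t\chi}y).$$
The monomial $x^b$ or $y^b$ has *weight* $\sum_i\chi_ib_i$. The weights form a discrete set.

Call a smooth symplectic map *balanced* if it fixes the origin and commutes with all $\delta_t$ on a $\delta$-invariant neighborhood of it. Such a neighborhood contains both axes, $\{y=0\}$ and $\{x=0\}$, and the map preserves them. A Hamiltonian is balanced if it is $\delta$-invariant. Its Taylor series is then $\sum_wW_w$, where $W_w$ is a polynomial of weight $w$ in $x$ and of weight $w$ in $y$.

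Two properties will be used.

**(B1)** *On the axes, the $k$-jets of a balanced map equal those of its Taylor polynomial of a sufficiently high degree, which depends only on $k$ and $\chi$.*

Indeed, the difference between the map and its Taylor polynomial of degree $K$ commutes with $\delta_t$. At the point $\delta_t(x,0)$ its $k$-jet is $O(e^{-(K+1-k)\chi_1t})$. Conjugating back to $(x,0)$ costs at most $e^{(k+1)\chi_dt}$. For large $K$, let $t\to\infty$. The other axis is treated in the same way. In particular, balanced maps act on each axis by polynomial automorphisms.

**(B2)** *Every balanced formal symplectic map is the Taylor series of a balanced map.*

Write the formal map as a linear map times the time-one flow of a formal Hamiltonian $\sum_wW_w$. Choose $N(x)$, smooth and positive for $x\ne0$, with $N(e^{-t\chi}x)=e^{-t}N(x)$. Let $\kappa$ be a cutoff equal to one near zero. On bounded sets, the invariant function $W_w\,\kappa(N(x)N(y)/c_w)$ has $C^k$ norm $O(c_w^{\,w-k\chi_d})$ when $w>k\chi_d$. These functions therefore have a smooth sum if $c_w\to0$ fast enough, and its flow gives the required map.

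The usual normal form procedure removes all unbalanced terms from the Taylor series of $T$, since the linearization acts on them with no eigenvalue of modulus one. Banyaga, de la Llave and Wayne [19] proved that two $C^\infty$ symplectic germs with the same Taylor series at a hyperbolic fixed point are $C^\infty$ symplectically conjugate. Together with (B2), this gives smooth canonical coordinates in which
$$T=\delta_1\Phi\tag{4}$$
near the origin. Here $\Phi$ is balanced, and all eigenvalues of $D\Phi(0)$ have modulus one.

Let $I$ and $J$ be the stable and unstable slices through $X_\beta$, restricted to a small neighborhood. They are subsets of the $x$ and $y$ axes.

### B. Areas of loops with a corner at the fixed point

A germ $u(y)$ with $u(0)=0$ defines a Lagrangian graph $x=\nabla u(y)$, which meets the $x$ axis at $\xi=\nabla u(0)$. A germ $s(x)$ similarly defines $y=\nabla s(x)$, which meets the $y$ axis at $\eta=\nabla s(0)$. Let $u_w$ and $s_w$ be the weight $w$ parts of their Taylor series.

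Balanced maps act on these graphs. Under the flow $\dot x=\partial_yW$, $\dot y=-\partial_xW$, the Hamilton–Jacobi equations are $\dot u=W(\nabla u,y)$ and $\dot s=-W(x,\nabla s)$. If $W_w$ is the lowest part of a balanced $W$, the parts of $u$ and $s$ of lower weight do not change, and
$$\dot u_w=W_w(\xi,y),\qquad \dot s_w=-W_w(x,\eta).\tag{5}$$

For large $t$, the two axes and the graphs $\delta_tu$ and $s$ bound a loop. Integrating $x\cdot dy$ around it gives the critical value
$$\operatorname*{crit}_{x,y}\big[u(e^{-t\chi}y)+s(x)-x\cdot y\big]\sim\sum_we^{-tw}a_w(u,s).\tag{6}$$
This is a smooth function of the entries of $e^{-t\chi}$, and the expansion is its Taylor series. Each $a_w$ is a polynomial in finitely many Taylor coefficients of $u$ and $s$. The map $\delta_{-t/2}$ makes the loop small, so the $a_w$ are unchanged when one balanced map is applied to both graphs.

Let the superscripts $w$ and $<$ denote the coordinates of weight equal to $w$ and less than $w$. Write $u_w=\xi^w\cdot y^w+\hat u(y^<)$ and $s_w=\eta^w\cdot x^w+\hat s(x^<)$. Then
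$$a_w=\xi^w\cdot\eta^w+\hat u(\eta^<)+\hat s(\xi^<)+b_w,\tag{7}$$
where $b_w$ is the value of $a_w$ for the two series truncated below weight $w$.

To see this, note that the critical point has $y=\eta+o(1)$ and $x=e^{-t\chi}(\xi+o(1))$. A variation $\delta u$ of weight $w$ changes the critical value at the rate $e^{-tw}(\delta u(\eta)+o(1))$. A variation $\delta s$ of weight $w$ changes it at the rate $e^{-tw}(\delta s(\xi)+o(1))$. Thus higher weights do not affect $a_w$. Adding first $s_w$ and then $u_w$ to the truncated series gives Eq. (7).

Now let $u_\xi$ and $s_\eta$ describe the leaves through $\xi\in I$ and $\eta\in J$. Put $Z_n=T^{-n}R(T^n\xi,\eta)$, and call $Z_n,TZ_n,\dots,T^nZ_n$ a *passage*. It begins exponentially close to $\xi$, ends exponentially close to $\eta$, and stays exponentially close to the axes.

Call a sequence *neutral* if it is a finite sum $\sum_jP_j(n)\mu_j^n$, with polynomials $P_j$ and $|\mu_j|=1$. A neutral sequence that tends to zero vanishes identically.

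**Lemma 1.** *The sequences $\Phi^{-n}\eta$ and $a_w(\Phi^nu_\xi,s_\eta)$ are neutral. For some $c>0$,*
$$A(T^n\xi,\eta)\sim\sum_we^{-nw}a_w(\Phi^nu_\xi,s_\eta),\qquad y(Z_n)=e^{-n\chi}\big(\Phi^{-n}\eta+O(e^{-cn})\big).\tag{8}$$

*Proof.* Composition with $\Phi$ acts linearly on jets of functions at the origin, with eigenvalues of modulus one. The Taylor coefficients of $\Phi^{\pm n}$ are therefore neutral. By (B1), so are their jets at any point of the axes.

Write $\Phi^n=(x_n,y_n)$. The Taylor coefficients of $\Phi^nu_\xi$ are polynomials in these jets and in the inverse of $\partial y_n/\partial y$ at $(\xi,0)$. By symplecticity this inverse is the transpose of $\partial x_n/\partial x$. This proves neutrality.

For the remainders, fix $k$ and $\varepsilon>0$. In a suitable norm, $D\Phi^{\pm1}$ has norm arbitrarily close to one near the origin. By the chain rule, the derivatives of $\Phi^{\pm n}$ up to order $k$ are $O(e^{\varepsilon n})$ on the ball of radius $e^{-\varepsilon n}$ about the origin. The same statement holds about $\xi$ and $\eta$, as follows from $\Phi^{\pm n}=\delta_{-\gamma n}\Phi^{\pm n}\delta_{\gamma n}$ with $|\gamma|$ small and of the appropriate sign. Since $\varepsilon$ is arbitrary, the inverse function theorem gives the same statement for the function $\Phi^nu_\xi$ about $y=0$.

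By Eq. (4), $u_{T^n\xi}(y)=(\Phi^nu_\xi)(e^{-n\chi}y)$. So $A(T^n\xi,\eta)$ is the critical value (6) with $u=\Phi^nu_\xi$ and $t=n$. The remainder of order $k$ in its Taylor expansion is $O(e^{-(k\chi_1-C_k\varepsilon)n})$, which proves the first formula. The second follows from $Z_n=\delta_{-n}\Phi^{-n}(T^nZ_n)$, since $T^nZ_n$ is exponentially close to $\eta$. ∎

### C. Consequences of fullness

A subset of $\mathbb R^d$ is *Zariski dense* if no nonzero polynomial vanishes on it. If $\Lambda$ is full, then $I$ and $J$ are Zariski dense. Otherwise, take a nonzero polynomial of least degree that vanishes on one of them. Its gradient is nonzero at some point of that set, so part of a slice lies in a hypersurface.

**Lemma 2.** *Suppose that $I$ and $J$ are Zariski dense. For every $k$ there is a $K$ with the following property. If a $C^K$ function $\psi$ on an open part of a leaf vanishes on $\Lambda$, then its $k$-jet vanishes on $\Lambda$. To obtain this conclusion at $\xi\in I$ on the leaf $U_\xi$, it suffices that $\psi(Z_n)$ be negligible for every $\eta\in J$. The symmetric statement holds on $S_\eta$.*

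*Proof.* Take $K\chi_1>k\chi_d$, and use $y$ as a coordinate on $U_\xi$. If the $k$-jet at $\xi$ is nonzero, the lowest nonzero part $\psi_w$ has $w\le k\chi_d$. By Eq. (8),
$$e^{nw}\psi(Z_n)=\psi_w(\Phi^{-n}\eta)+o(1).$$
The neutral sequence on the right tends to zero, so it vanishes at $n=0$. Thus $\psi_w$ vanishes on $J$, a contradiction.

Every point of $\Lambda\cap S(X_\beta)$ is carried into $I$ by an iterate of $T$. These points are dense in every unstable slice, so continuity of the jet completes the proof for unstable leaves. Stable leaves are treated with $T^{-1}$. ∎

It follows that *a smooth function on phase space that vanishes on $\Lambda$ vanishes there to infinite order.* Indeed, its derivatives along both leaves vanish on $\Lambda$, so its gradient does, and the argument can be repeated.

Lemma 2 also shows that Zariski density of $I$ and $J$ is equivalent to fullness. Products of full sets, such as horseshoes of uncoupled rotors, are therefore full whatever their resonances.

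For a generic criterion, suppose that the contracting multipliers $\lambda_i$ of $X_\beta$ satisfy $\lambda^a\ne\lambda^b$ for all distinct multi-indices $a,b$. The normal form can then be taken linear on both axes. If a point on an axis has no vanishing component in the eigenbasis, its orbit is Zariski dense, by the Vandermonde determinant. Hence $\Lambda$ is full if it contains one homoclinic orbit with this property on both axes. The first condition excludes countably many hypersurfaces of multipliers. The second is open, and is achieved by an arbitrarily small perturbation supported near a point of the homoclinic orbit.

### D. Recovering the fixed point from the areas

**Lemma 3.** *If (a) holds, then $d=d'$ and $\chi=\chi'$. There is a balanced map $G$ such that $Gu_\xi=u'_{h\xi}$ and $Gs_\eta=s'_{h\eta}$ as Taylor series, for all $\xi\in I$ and $\eta\in J$. Moreover, $GT-T'G$ vanishes to infinite order on the axes near the origin.*

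*Proof.* Restrict at first to the heteroclinic points in (a). They are dense in $I$ and $J$, hence Zariski dense, and the same is true of their images under $h$. Compare the expansions (8) for the two systems, one weight at a time. At each weight the difference of the coefficients is neutral and tends to zero, so it vanishes. Setting $n=0$ gives
$$a_w(u_\xi,s_\eta)=a'_w(u'_{h\xi},s'_{h\eta}).$$

The map $G$ is built by induction over the weights occurring in either system. At each step a balanced map is applied to all the unprimed graphs. This preserves both the $a_w$ and Zariski density.

Suppose that the exponents below $w$ agree, with multiplicity, and that corresponding graphs agree below weight $w$. The terms $b_w$ then coincide, and Eq. (7) gives
$$\xi^w\cdot\eta^w+\hat u_\xi(\eta^<)+\hat s_\eta(\xi^<)=\xi'^w\cdot\eta'^w+\hat u'_\xi(\eta^<)+\hat s'_\eta(\xi^<).\tag{9}$$
Here all primed quantities are regarded as functions of the labels $\xi$ and $\eta$.

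Let $\mathcal F$ and $\mathcal G$ be the spaces of all functions of $\xi$ and of $\eta$. Let $\mathcal P\subset\mathcal F$ and $\mathcal Q\subset\mathcal G$ consist of the polynomials of weight $w$ in $\xi^<$ and in $\eta^<$. In $(\mathcal F/\mathcal P)\otimes(\mathcal G/\mathcal Q)$, Eq. (9) becomes
$$\xi^w\cdot\eta^w=\xi'^w\cdot\eta'^w.$$
By Zariski density, the components of each of these four vectors are linearly independent in the relevant quotient. Both sides are therefore shortest representations of the same tensor. Hence $w$ has the same multiplicity, possibly zero, in $\chi$ and $\chi'$, and
$$\eta'^w=C\eta^w+Q(\eta^<),\qquad \xi'^w=(C^{\mathsf T})^{-1}\xi^w+P(\xi^<).$$
Here $C$ is invertible, and $P$ and $Q$ are vectors of polynomials of weight $w$.

A linear canonical change of $(x^w,y^w)$ makes $C=1$. The time-one flows of $-x^w\cdot Q(y^<)$ and $y^w\cdot P(x^<)$ then remove $Q$ and $P$. None of these maps alters lower weights. Equation (9) now reads
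$$(\hat u'_\xi-\hat u_\xi)(\eta^<)=-(\hat s'_\eta-\hat s_\eta)(\xi^<).$$
The left side belongs to $\mathcal F\otimes\mathcal Q$ and the right side to $\mathcal P\otimes\mathcal G$. Their common value is therefore a balanced polynomial $W(\xi^<,\eta^<)$. By Zariski density,
$$\hat u'_\xi-\hat u_\xi=W(\xi^<,\cdot),\qquad \hat s'_\eta-\hat s_\eta=-W(\cdot,\eta^<).$$
The flow of $W$ leaves $\xi$ and $\eta$ fixed, because $W$ has no terms linear in $x$ or in $y$. By Eq. (5), its time-one map removes both differences. This completes the step.

The degrees of the Hamiltonians used tend to infinity with $w$, so the composition converges formally. Let $G$ be a realization given by (B2). By (B1) it matches all Taylor coefficients of the graphs. Continuity extends this to all of $I$ and $J$.

Finally, the balanced map $\Psi=G^{-1}T'^{-1}GT$ fixes the Taylor series of every $u_\xi$. It fixes $I$, and hence the whole $x$ axis, so its linear part is the identity. Formally it is then the time-one map of a balanced Hamiltonian with no terms linear in $y$. If that Hamiltonian had a lowest nonzero part $W_w$, Eq. (5) would give $W_w(\xi,\cdot)=0$ for all $\xi\in I$, which is impossible. Thus $\Psi$ has the Taylor series of the identity, and (B1) gives the last assertion. ∎

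### E. From one leaf to all leaves

Call a map on $\Lambda$ *smooth along unstable leaves* if, for every $k$, it extends from each unstable slice to the leaf with a uniform $C^k$ bound. By Lemma 2, its derivatives along the leaves at points of $\Lambda$ do not depend on the extension, provided that $k$ is large. By the Arzelà–Ascoli theorem they are continuous on $\Lambda$.

**Lemma 4.** *Let $\sigma$ be a continuous map from $\Lambda$ to a manifold, with $\sigma T=\Gamma\sigma$ for a smooth map $\Gamma$. If $\sigma|_J$ extends smoothly to $U_{X_\beta}$ near $X_\beta$, then $\sigma$ is smooth along unstable leaves.*

*Proof.* Embed the target in a Euclidean space, and extend $\Gamma$ from a neighborhood of $\sigma(\Lambda)$ with bounded derivatives. There are $L>1>\theta$ such that the derivatives of $\Gamma^n$ of order $j$ are $O(L^{jn})$, while those of $T^{-n}$ along unstable leaves are $O(\theta^n)$. Choose $k_0$ with $L\theta^{k_0+1}<1$. Let $k$ exceed the number $K$ that Lemma 2 assigns to $k_0$.

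Given $m$, call $X\in\Lambda$ *good* if $\sigma T^{-m}$ extends from the slice to a map $g$ on $U_X$ with $\|g-g(X)\|_{C^k}\le1$. For large $m$, all points of $J$ are good.

Let $X$ be good. By uniform continuity of $\sigma$, the difference $g-g(X)$ is uniformly small on the slice when $m$ is large. Its $k_0$-jet at $X$ is then bounded by a number $\varepsilon_m\to0$ that is independent of $X$ and $g$. Otherwise a subsequence would converge in $C^{k-1}$ to a function on some leaf $U_Y$ with a nonzero $k_0$-jet at $Y$. This function vanishes on the slice near $Y$, because each point $Z$ there is the limit of $R(X,Z)$ as $X\to Y$. That contradicts Lemma 2.

Taylor's formula and the chain rule now give
$$\|gT^{-n}-g(X)\|_{C^k(U_{T^nX})}\le\tau=C\big(\theta^{(k_0+1)n}+\varepsilon_m\big),$$
with $C$ independent of $n$ and $m$. The map $\Gamma^ngT^{-n}$ extends $\sigma T^{-m}$ on the slice of $T^nX$. In $C^k$ it differs from its value at $T^nX$ by $O\big(\sum_{j=1}^k(L^n\tau)^j\big)$. This is less than one if first $n$ and then $m$ are taken large.

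Thus $T^nX$ is good whenever $X$ is, and so all of $\Lambda\cap U(X_\beta)$ is good. At these points $\Gamma^mg$ extends $\sigma$ with a uniform $C^k$ bound. They are dense in $\Lambda$, and taking limits as above gives uniform $C^{k-1}$ extensions on every leaf. ∎

For invertible $\Gamma$ the same lemma applies to stable leaves, with $I$ in place of $J$.

### F. The smooth canonical transformation

Suppose that a function $\phi$ on $\Lambda$ is smooth along both families of leaves. Let $D\phi(X)$ be the linear form on the tangent space whose restrictions to the two leaves are its derivatives along them. This operation obeys the chain rule. The aim is to construct
$$\sigma_a=(X,h,Dh,\dots,D^ah)$$
for every $a$. Differentiating $hT=T'h$ gives $\sigma_aT=\Gamma_a\sigma_a$, where $\Gamma_a$ is a diffeomorphism of the bundle of such lists. Let $G_a$ be the corresponding list of ordinary derivatives of $G$. By Lemma 3 it satisfies the same relation, up to terms vanishing to infinite order on the axes.

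Assume (a). The following statement is proved by induction:

**(P$_a$)** *The map $\sigma_a$ is defined and continuous. For each $\xi\in I$ and $\eta\in J$, the maximum of $|\sigma_a-G_a|$ along the passage is negligible.*

Begin with $a=0$. By Lemma 3, $G(Z_n)$ is negligibly close to a point $Z'$ of $U'_{h\xi}$, and $G(T^nZ_n)$ is negligibly close to $S'_{h\eta}$. The points $G(T^jZ_n)$ form an orbit of $T'$ up to negligible errors, which $n$ iterations amplify at most exponentially. Hence $T'^nZ'$, which lies on $U'_{hT^n\xi}$, is negligibly close to $G(T^nZ_n)$ and so to $S'_{h\eta}$. By transversality it is negligibly close to the intersection of these two leaves, which is $h(T^nZ_n)$. Iterating backward gives (P$_0$).

Now assume (P$_a$). Letting $n\to\infty$ shows that $\sigma_a=G_a$ on $I\cup J$. By Lemma 4, $\sigma_a$ is smooth along both families of leaves. So $\sigma_{a+1}$ is defined and continuous.

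By the last part of Lemma 2, all derivatives of $\sigma_a-G_a$ along $U_\xi$ vanish at $\xi$. Its unstable derivative at $Z_n$ is therefore negligible. Likewise, its stable derivative at $T^nZ_n$ is negligible. The differentiated invariance relations carry the first estimate forward along the passage and the second backward. Each step loses a bounded factor and adds a negligible error. This proves (P$_{a+1}$).

The tensors $D^ah$ are symmetric. Indeed, at each point of the dense set $\Lambda\cap U(X_\beta)$ they are the derivatives of a smooth map $T'^nGT^{-n}$. For the same reason $Dh$ is symplectic on $\Lambda$.

By repeated use of the chain rule and Lemma 2, the Taylor series of $D^ah$ along either leaf at $X$ is the restriction of $\sum_jD^{a+j}h(X)(Y-X)^j/j!$. For $Y\in\Lambda$ on either leaf of $X$, it follows that
$$D^ah(Y)=\sum_{j<k}\frac{1}{j!}D^{a+j}h(X)(Y-X)^j+O(|Y-X|^k)\tag{10}$$
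uniformly. Expanding from $X$ to $R(X,Y)$, and from there to $Y$, gives Eq. (10) for all nearby pairs.

These are the hypotheses of Whitney's extension theorem [20], which supplies a $C^\infty$ map $H$ with derivatives $D^ah$ on $\Lambda$. It is injective on $\Lambda$ with invertible derivative, and hence is a diffeomorphism near $\Lambda$. Both $H^*\Omega'-\Omega$ and $HT-T'H$ vanish on $\Lambda$. By Sec. III C they vanish there to infinite order, which proves (c).

Conversely, assume (c). By Lemma 2, $H$ sends each leaf to a manifold tangent to the corresponding primed leaf to infinite order at points of $\Lambda'$. This is uniform by compactness. The image of a loop of size $|X-Y|$ therefore differs from the primed loop by $O(|X-Y|^k)$ in $C^1$, for every $k$. The same bound holds for $H^*\Omega'-\Omega$ on a small spanning disc. This gives (b).

### G. Analytic maps

It remains to show that the Taylor series of $H$ converge and fit together. At each $X\in\Lambda$, take centered analytic coordinates $(x,y)$ with $U_X=\{x=0\}$. Choose them from a compact family of charts that are holomorphic on a fixed complex ball, and do the same at $hX$. Replace $T$ by a power, so that $T^{-1}$ contracts the complexified unstable leaves strongly. Write the Taylor series of $H$ at $X$ as
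$$\sum_bc_{X,b}(y)\,x^b.$$
Below, $\theta<1$ bounds the contraction rates, and $L>1$ bounds the expansion rates of the maps involved.

**Step 1: convergence along leaves.** *There is a complex ball $B=\{|y|<r\}$ on which every $c_{X,b}$ converges, with a bound depending only on $b$. The sums give the derivatives of $H$ at the points of $\Lambda\cap B$.*

Let $g_X(y)=\sum_jg_{X,j}y^j$ be the Taylor series of $\sigma_a$ along $U_X$, in centered charts. Then $g_{T^nX}=\Gamma_a^ng_XT^{-n}$. Choose $k_0\ge1$ with $L\theta^{k_0+1}<1$, and put
$$q_k(r)=\sup_X\sum_{k_0<|j|\le k}|g_{X,j}|\,r^{|j|}.$$
The coefficients up to order $k_0$ are uniformly bounded. Suppose that $q_k(r)\le r$, with $r$ below a threshold that depends on $n$ but not on $k$. Substituting majorants in the invariance relation gives
$$q_k(r)\le CL^n\theta^{(k_0+1)n}r+C_nr^{k_0+1}.$$
This is at most $r/2$ if first $n$ is taken large and then $r$ small. The continuous function $q_k(r)/r$ tends to zero with $r$, so it cannot reach one on an interval that is independent of $k$. Hence $g_X$ converges with uniform bounds.

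For $Y\in\Lambda\cap U_X$ near $X$, the sum of the series and $\sigma_a$ differ negligibly at $T^{-n}Y$. Applying $\Gamma_a^n$ and letting $n\to\infty$ shows that they agree at $Y$.

Fix $B$ using $a=0$. For $a>0$, the map $\Gamma_a$ is polynomial in the derivative components. Finitely many applications of the invariance relation therefore extend these conclusions to the same $B$.

**Step 2: a two-constants inequality.** *There is an $\omega>0$ with the following property on every leaf. If $\phi$ is holomorphic on $B$, with $|\phi|\le1$ on $B$ and $|\phi|\le\varepsilon$ on $\Lambda\cap B$, then $|\phi|\le\varepsilon^\omega$ on $B/2$.*

For a plurisubharmonic function $v$, put $\Delta(v)=\sup_Bv-\sup_{B/2}v$. A *cell* is a set $T^{-n}B_{T^nY}$ with $Y\in\Lambda$ and $n\ge1$, identified with $B$ through $T^n$. The claim is that, for some uniform $C\ge1$, every $v$ with $\Delta(v)\le1$ has a cell inside $B/2$ on which
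$$\Delta(v)\le\tfrac12,\qquad \sup v\ge\sup_Bv-C.$$

If not, take counterexamples with $C\to\infty$, normalized by $\sup_Bv=0$. Along a subsequence the leaves converge, and the functions converge in $L^1_{\rm loc}$ to a plurisubharmonic $v\not\equiv-\infty$. Suprema over relatively compact balls converge as well, by Hartogs' lemma [21].

Choose $\ell>0$ with $\ell\log L<1/2$. Siu's theorem [22] states that the points at which $v$ has Lelong number at least $\ell$ form a proper analytic subset. By Lemma 2, some $Y\in\Lambda\cap B/4$ lies outside it. Thus the supremum of $v$ on the ball of radius $t$ about $Y$ exceeds $\ell\log t$ for small $t$.

The $n$th cell about $Y$ contains a ball of radius $cL^{-n}$. The supremum $m_n$ of $v$ on it is therefore at least $-n\ell\log L-O(1)$. The value of $\Delta$ on this cell is at most $m_n-m_{n+1}$, so it is less than $1/2$ for some $n$. By the product structure, the approximating leaves have cells converging to this one. These cells work for the supposed counterexamples, which proves the claim.

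Now let $v=\log|\phi|$, with $\phi$ nonconstant. Apply the claim to $v/\Delta(v)$, then to twice that function on the resulting cell, and so on. The nested cells shrink to a point of $\Lambda$, and
$$\log\varepsilon\ge\sup_Bv-2C\Delta(v).$$
Since $\sup_Bv\le0$, the inequality follows with $\omega=1/(2C)$.

**Step 3: convergence across leaves.** Set
$$N_k(\rho)=\sup_X\sup_{y\in B}\sum_{1\le|b|\le k}|c_{X,b}(y)|\,\rho^{|b|}.$$
It will be shown that $N_k(\rho)\le1$ implies $N_k(2\rho)\le1$ whenever $\rho\le\rho_0$, with $\rho_0$ independent of $k$. Since $N_k(\rho)\to0$ as $\rho\to0$, this gives $N_k(\rho_0)\le1$ for all $k$.

Let $P_X=\sum_{|b|\le k}c_{X,b}x^b$, and choose $k_0$ with $L\theta^{(k_0+1)/2}<1$. If $N_k(\rho)\le1$, then for $|x|\le\theta^{n/2}\rho$,
$$|P_X(x,y)-c_{X,0}(y)|\le C\rho+\theta^{(k_0+1)n/2}.\tag{11}$$

Take $Y\in\Lambda\cap B$, with coordinate $y_Y$, and consider the function
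$$x\mapsto T'^{-n}P_{T^nY}T^n(x,y_Y),\qquad |x|\le m\rho,\quad m=c\,\theta^{-n/2}.$$
For a small constant $c$, and $\rho$ small in terms of $n$, the point $T^n(x,y_Y)$ has transverse coordinate at most $\theta^{n/2}\rho$ and leaf coordinate $O_n(\rho)$. By Eq. (11), the function is defined and varies by less than one if first $n$ is large and then $\rho$ is small. Its Taylor coefficients up to order $k$ are the $c_{X,b}(y_Y)$.

Cauchy's inequality gives $\rho^{|b|}|c_{X,b}|\le m^{-|b|}$ on $\Lambda\cap B$, for $1\le|b|\le k$. The same quantity is at most one on $B$. Step 2, applied to each component, gives
$$\rho^{|b|}|c_{X,b}|\le m^{-\omega|b|}\quad\text{on }B/2.$$

Finally, $T^{-1}$ maps $\{|x|\le4\rho\}\times B$ into $\{|x|\le C\rho\}\times B/2$. On the former set,
$$T'P_XT^{-1}(x,y)=c_{TX,0}(y)+O(\rho+m^{-\omega}),$$
with constants independent of $k$ and $n$. The coefficients of $x^b$ on the left are the $c_{TX,b}$ for $|b|\le k$. Cauchy's inequality now gives $N_k(2\rho)=O(\rho+m^{-\omega})$. This is less than one if first $n$ is large and then $\rho_0$ is small, as required.

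The Taylor series at each $X$ therefore converges on a neighborhood of uniform size. By Step 1 and its counterpart for $T^{-1}$, the sums at nearby points of a common unstable or stable slice coincide. Passing through $R(X,Y)$ shows that the sums at any two nearby points coincide. They define one analytic map near $\Lambda$. For this map, $H^*\Omega'-\Omega$ and $HT-T'H$ are analytic and vanish to infinite order on $\Lambda$, so they vanish near $\Lambda$. This completes the proof of the theorem. ∎

## IV. Conclusions

Equation (2) extracts one number from a heteroclinic tangle, the action difference of its fixed points. When the tangle belongs to a full horseshoe, the asymptotics of the loops at one fixed point determine the map to infinite order on the entire horseshoe, up to a canonical transformation. For analytic maps they determine it on an open neighborhood. This holds in every dimension and does not require convergence of any normal form.

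Among full horseshoes with the same symbolic dynamics, action differences consequently fix all stability matrices, all Lyapunov exponents and the Hausdorff dimension. In particular, the magnitudes of the leading amplitudes in a trace formula are determined by the actions, labeled by their orbits.

The product example shows that fullness cannot simply be dropped. The proof does not treat finite smoothness, which Ref. [9] covers for one degree of freedom. It also leaves open whether the areas determine the potential of a kicked system in its original coordinates.
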